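\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}
\newcommand{\bs}{\backslash}
\newcommand{\simto}{\mathrel{\overset{\sim}{\to}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
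\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\title[Symmetric spaces over close local fields]{Symmetric spaces over close local fields and equivariant principal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ and $F'$ be nonarchimedean local fields whose rings of integers agree modulo the $n$th power of the maximal ideal. We show that, in odd residue characteristic, every symmetric space of a tamely ramified reductive group over $F$ has a counterpart over $F'$ with the same space of functions in depth less than $n$. The same holds, at almost all primes, for every homogeneous spherical variety of a split group over a number field. This extends Kazhdan's theory of close fields to the relative setting, with no loss between the closeness of the fields and the depth. The proof identifies double cosets with equivariant bundles on the surface $z_1z_2=t$, where inversion becomes the exchange of the coordinates.
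\end{abstract}

\maketitle

\section{Introduction}

\subsection{Outline}

Let $F$ be a nonarchimedean local field, with ring of integers $\cO$, uniformizer $\varpi$, and residue field $k$ of characteristic $p$. Fix an integer $n\geq1$ and put $R=\cO/\varpi^n$. Another local field $F'$ is \emph{$n$-close} to $F$ if the corresponding quotient of its ring of integers is isomorphic to $R$. Let $G$ be a split connected reductive group over $\Z$, and let $K_n=\ker(G(\cO)\to G(R))$. Three kinds of object can be compared over close fields:
\begin{itemize}
\item The Galois group modulo its $n$th upper ramification subgroup. This is the same for $n$-close fields, by a theorem of Deligne~\cite{deligne}.
\item The Hecke algebra of $G(F)$ with respect to $K_n$. This is the same for sufficiently close fields, by a theorem of Kazhdan~\cite{kazhdan}.
\item The Hecke module $C_c^\infty(X(F))^{K_n}$, where $X$ is a symmetric space or, more generally, a spherical variety. It records which representations are distinguished, and with what multiplicity.
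\end{itemize}

The third comparison was taken up by Aizenbud, Avni and Gourevitch~\cite{aag}, who established it for two families of pairs of general linear groups. We establish it for all symmetric spaces of tamely ramified groups when $p$ is odd, assuming only that the fields are $n$-close.

In the simplest case, $X=\{x\in G\mid\theta(x)=x^{-1}\}$ for an involution $\theta$ of $G$ that preserves a split maximal torus. Our starting point is then the diagram
\begin{equation}\label{eqn:diagram}
\vcenter{\xymatrix{
K_n\bs X(F)\ \ar@{^{(}->}[r]\ar[d]_{\wr} & K_n\bs G(F)/K_n\ar[d]^{\wr}\\
\Bun_G(R)^{\sigma}\ \ar@{^{(}->}[r] & \Bun_G(R)
}}
\end{equation}
Here $\Bun_G(R)$ classifies framed $\Gm$-equivariant $G$-bundles on $\Spec R[z_1,z_2]/(z_1z_2-\varpi)$, and $\sigma$ applies $\theta$ and exchanges $z_1$ with $z_2$. The bottom row involves only the truncated ring.

The idea comes from Henderson~\cite{henderson}. Braverman and Finkelberg~\cite{bf} had identified an open subset of the complex affine Grassmannian with a space of $\Gm$-equivariant bundles on the plane. Henderson showed that inversion of loops corresponds to exchanging the coordinates, so that the solutions of $g(-t)=g(t)^{-1}$ become the bundles fixed by a Weyl group element. His equation is that of the symmetric space of a ramified quadratic extension. We use the same geometry over $R$, and over the ring obtained by gluing the rings of integers of $F$ and $F'$ along $R$.

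\subsection{The main theorems}

From now on $F'$ is $n$-close to $F$. Let $\bG$ be a connected reductive $F$-group that splits over a tamely ramified extension. In \S\ref{ss:transfer} we transfer it to an $F'$-group $\bG'$; the extended buildings of the two groups turn out to share an apartment $\cA$. If $\bG$ is split, then $\bG'$ is split with the same root datum.

For $a\in\cA$, let $U_a=\bG(F)_{a,n}$ be the Moy--Prasad subgroup of depth $n$, and let $\eps_a$ be its Haar probability measure. For a split group, $U_0=K_n$. Let $\cH_{a,b}$ be the $\Z[1/p]$-module with basis the measures $\eps_ag\eps_b$, for $g\in U_a\bs\bG(F)/U_b$. Primes denote the corresponding objects over $F'$. We first need the following form of Kazhdan's theorem, in which $p$ is arbitrary.

\begin{thm}\label{thm:group}
For $a,b\in\cA$ there are bijections
\[ U_a\bs\bG(F)/U_b\simto U'_a\bs\bG'(F')/U'_b \]
whose linear extensions $\cH_{a,b}\simto\cH'_{a,b}$ respect convolution. They induce an equivalence $\pi\mapsto\pi'$ between the categories of smooth complex representations of depth less than $n$ of $\bG(F)$ and of $\bG'(F')$.
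\end{thm}

Kazhdan's theorem for split groups, and its extension to all reductive groups by Ganapathy~\cite{gan2}, assume that the fields are $n_1$-close for a sufficiently large $n_1$. That $n_1=n$ suffices was shown for general linear groups by Lemaire~\cite{lemaire} and for split groups by Ganapathy~\cite{gan1}, using presentations of the Hecke algebras. Ganapathy and He~\cite{gh} have given such presentations for groups that split over an unramified extension. Our proof uses no presentation, and allows tame ramification.

Now let $\theta$ be an $F$-involution of $\bG$, with fixed subgroup $\bH$. The group $\bG$ acts on $X=\{x\in\bG\mid\theta(x)=x^{-1}\}$ by $g\cdot x=gx\theta(g)^{-1}$, and the orbit of $1$ in $X(F)$ is $\bG(F)/\bH(F)$. Our main result is:

\begin{thm}\label{thm:symmetric}
Suppose that $p$ is odd. The transfer can be chosen so that $\theta$ gives an involution $\theta'$ of $\bG'$, and there are bijections
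\[ U_a\bs X(F)\simto U'_a\bs X'(F')\qquad(a\in\cA) \]
for which the isomorphisms $C_c^\infty(X(F))^{U_a}\simto C_c^\infty(X'(F'))^{U'_a}$ intertwine the actions of $\cH_{a,b}$ and $\cH'_{a,b}$. They match $\bG(F)/\bH(F)$ with $\bG'(F')/\bH'(F')$. For every $\pi$ of depth less than $n$ and every $i\geq0$,
\[ \Ext^i_{\bH(F)}(\pi,\C)\cong\Ext^i_{\bH'(F')}(\pi',\C). \]
\end{thm}

The closest earlier result is~\cite[Theorem B]{aag}. It requires a relative Cartan decomposition that is uniform in the field, a hypothesis verified there for
\[ (\GL(r+s),\GL(r)\times\GL(s))\quad\text{and}\quad(\GL(r+1)\times\GL(r),\GL(r)). \]
Its proof relies on finite generation and gives no bound on how close the fields must be. See also Dhar~\cite{dhar}, on more general coefficients and on distinction over close fields. To our knowledge, the conclusion of Theorem~\ref{thm:symmetric} was not known for general symmetric spaces of split groups, even with the fields assumed arbitrarily close. The theorem is false for $p=2$; see \S\ref{ss:example}.

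\begin{rmk}
A local field of characteristic $p$ is $n$-close to one of characteristic zero for every $n$. Hence a bound on $\dim\Hom_{\bH'(F')}(\pi',\C)$ for irreducible $\pi'$, valid for all the transfers of $(\bG,\theta)$ to characteristic zero, also holds in characteristic $p$. In particular, multiplicity one passes to positive characteristic.
\end{rmk}

\begin{rmk}
Any two fields with the same residue field are $1$-close. So the theorem compares $\Q_p$ itself with $\mathbb{F}_p((t))$, in all depths less than $1$. For a split group, the bijection of Theorem~\ref{thm:group} at $a=b=0$ is the identity on $G(R)$. It follows that the spherical and Iwahori Hecke modules of a $p$-adic symmetric space agree, together with their bases of orbits, with those of its counterpart over $k((t))$. The latter can be studied geometrically, as in~\cite{cy}.
\end{rmk}

\subsection{Spherical varieties}

Let $G$ be split, and let $X$ be a $G$-scheme over the Witt ring $W(k)$. A \emph{log homogeneous compactification} of $X$ is a smooth projective $G$-scheme $\overline X\supset X$ over $W(k)$, with a $G$-linearized ample line bundle, such that:
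\begin{itemize}
\item $\overline X\smallsetminus X$ is a relative normal crossing divisor $D=D_1+\dots+D_r$, with each $D_j$ smooth and $G$-stable;
\item the Lie algebra of $G$ generates the relative logarithmic tangent bundle $T_{\overline X}(-\log D)$.
\end{itemize}

\begin{thm}\label{thm:spherical}
If $X$ has a log homogeneous compactification, there are bijections $U_a\bs X(F)\simto U'_a\bs X(F')$ that intertwine the actions of $\cH_{a,b}$ and $\cH'_{a,b}$. Thus the equivalence of Theorem~\ref{thm:group} matches the summands of depth less than $n$ in $C_c^\infty(X(F))$ and $C_c^\infty(X(F'))$. Every homogeneous spherical $G$-variety over a number field has a model that satisfies the hypothesis at almost all finite places.
\end{thm}

We do not determine the excluded places. In particular, Theorem~\ref{thm:spherical} alone does not recover the result of~\cite{aag} on $(\GL(r+1)\times\GL(r),\GL(r))$ at every prime.

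\subsection{Structure of the paper}

Section~\ref{sect:recollections} collects standard material on tame extensions, filtration subgroups and descent.

In Section~\ref{sect:moduli} we describe double cosets by bundles, and deduce that a pair of double cosets over the two fields can be compared by looking at minors. As a result, a small change of base point in the building costs only a small amount of precision, uniformly over the group. Because the filtrations over a local field have discrete jumps, this loss can be recovered; see \S\ref{ss:moving}.

In Section~\ref{sect:hecke} we write every Hecke operator as a product of translations and small changes of base point, and prove Theorems~\ref{thm:group} and~\ref{thm:symmetric}. Section~\ref{sect:spherical} proves Theorem~\ref{thm:spherical}.

\section{Recollections}\label{sect:recollections}

\subsection{Tame extensions of close fields}

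Fix an isomorphism $\cO/\varpi^n\cong\cO'/\varpi'^n$, with $\varpi'$ chosen to correspond to $\varpi$, and use it to identify the residue fields. It is then an isomorphism of $W(k)$-algebras.

Let $e$ be prime to $p$, and let $l/k$ be a finite extension containing all $e$th roots of unity. The \emph{standard extension} $E/F$ attached to $(e,l)$ has ring of integers
\[ \cO_E=(\cO\otimes_{W(k)}W(l))[\tau]/(\tau^e-\varpi). \]
We allow $E=F$. The same formula defines $E'/F'$. The unions of these fields are the maximal tame extensions $L/F$ and $L'/F'$. We fix compatible powers $\varpi^r\in L$ and $\varpi'^r\in L'$ for $r\in\Z_{(p)}$, with $\tau=\varpi^{1/e}$, and normalize valuations by $\val(\varpi)=1$.

The formula for $\cO_E$ identifies $\Gal(L/F)$ with $\Gal(L'/F')$; call this group $\Delta$. It also gives a $\Delta$-equivariant isomorphism $\cO_L/\varpi^n\cong\cO_{L'}/\varpi'^n$. For $s\in\Z_{(p)}\cap(0,n]$, define the local ring
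\[ A_s=\{(z,z')\in\cO_L\times\cO_{L'}\mid z\equiv z'\bmod\varpi^s\}. \]
We underline pairs, as in $\ul z=(z,z')$, but write just $\varpi^r$ for $(\varpi^r,\varpi'^r)$. The group $\Delta$ preserves $A_s$ and multiplies $\varpi^r$ by units of $A_n$. If $s\in\frac1e\Z$, then $A_{s,E}=A_s\cap(E\times E')$ is a complete noetherian local ring with residue field $l$. In it $\tau$ is not a zero divisor, and $A_{s,E}[\tau^{-1}]=E\times E'$.

A relation between a $U$-set $Y$ and a $U'$-set $Y'$ \emph{pairs off the orbits} if there is a bijection $\beta:U\bs Y\to U'\bs Y'$ such that $y$ is related to $y'$ exactly when $\beta(Uy)=U'y'$. If two relations pair off the same orbits and one implies the other, they are equal.

\subsection{Moy--Prasad subgroups}

Our reference for Bruhat--Tits theory is~\cite{kp}. Let $G$ be split over $\Z$, with split maximal torus $T$, cocharacter lattice $\Lambda$ and root subgroups $u_\alpha$. Regard $V=\Lambda\otimes\R$ as the apartment of $T$ in the extended building of $G(E)$, so that $\varpi^\mu$ acts by $a\mapsto a-\mu$. Fix a norm on $V$. Elements of $\Z_{(p)}$ and of $\Lambda\otimes\Z_{(p)}$ are called \emph{$p$-integral}; they are dense in $\R$ and in $V$.

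For $a\in V$ and $r\geq0$, the group $G(E)_{a,r}$ is generated by the elements $u_\alpha(z)$ with $\val(z)+\langle\alpha,a\rangle\geq r$ and by the depth-$r$ subgroup of $T(\cO_E)$. Put $K_r(E)=G(E)_{0,r}$. We use the following facts.
\begin{itemize}
\item If $a\in\frac1e\Lambda$, then $G(E)_{a,r}=\varpi^{-a}K_r(E)\varpi^a$.
\item For $r>0$, the group $G(E)_{a,r}$ lies in the big cell for every choice of positive roots, and is the product of its intersections with $T(E)$ and the root subgroups. In particular $G(E)_{a,r}=G(E)\cap G(E_1)_{a,r}$ for $E\subset E_1$.
\item For $r>0$, the quotient $G(E)_{a,r}/G(E)_{a,r+}$ is an $l$-vector space on which $G(E)_{a,0}$ acts linearly. It is nonzero only for a discrete set of $r$.
\item We have $G(E)=G(E)_{a,0}\,N_G(T)(E)\,G(E)_{b,0}$. If $gb=a$ in the building, then $g\in G(E)_{a,0}\,\nu$ for some $\nu\in N_G(T)(E)$ with $\nu b=a$.
\end{itemize}
Discreteness of the valuation also gives, for $r>0$ and all $b$ sufficiently near $a$,
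\begin{equation}\label{eqn:nested}
G(E)_{a,r+}\subset G(E)_{b,r}\subset G(E)_{a,r}.
\end{equation}
The middle group is then normal in the last.

\subsection{Fixed points}

Let $U$ be a profinite group with a chain of open normal subgroups $U=U^0\supset U^1\supset\cdots$ that has trivial intersection, and whose quotients $U^i/U^{i+1}$ are $l$-vector spaces. Let $U$ act continuously on a Hausdorff space $Y$. The action has \emph{linear stabilizers} if, for all $y$ and $i$, the image in $U^i/U^{i+1}$ of the stabilizer of $y$ in $U^i$ is an $l$-subspace. Moy--Prasad subgroups will always carry their Moy--Prasad filtration.

The next lemma is a familiar combination of Glauberman's lemma and Galois descent.

\begin{lem}\label{lem:descent}
Let a finite group $\Gamma$ act on $l$ with kernel of order prime to $p$. Suppose that it acts compatibly on $U$ and $Y$, preserving each $U^i$ and acting semilinearly on $U^i/U^{i+1}$. If the action of $U$ has linear stabilizers, then
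\[ U^\Gamma\bs Y^\Gamma\to(U\bs Y)^\Gamma \]
is bijective.
\end{lem}

\begin{proof}
A semilinear representation of $\Gamma$ over $l$ has no higher cohomology: take invariants under the kernel, and then use the normal basis theorem.

Suppose that $U^iy$ is $\Gamma$-stable. Then $U^{i+1}\bs U^iy$ is a torsor under the quotient of $U^i/U^{i+1}$ by a $\Gamma$-stable $l$-subspace, so it has a fixed point. A stable $U$-orbit therefore contains a decreasing sequence of stable $U^i$-orbits. These are compact, and their intersection is a single point, which is fixed. This proves surjectivity.

If $y_1,y_2\in Y^\Gamma$ lie in one orbit, then $\{u\in U\mid uy_1=y_2\}$ is a $\Gamma$-stable torsor under the stabilizer of $y_1$. That stabilizer is profinite and filtered by semilinear representations. The same argument gives a fixed $u$, proving injectivity.
\end{proof}

\begin{lem}\label{lem:linear}
For $a,b\in V$ and $s>0$, the action of $G(E)_{a,s}\times G(E)_{b,s}$ on $G(E)$ by $(u,v)\cdot g=ugv^{-1}$ has linear stabilizers.
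\end{lem}

\begin{proof}
By the Bruhat decomposition we may assume that $g\in N_G(T)(E)$. Replacing $b$ by $gb$, we may assume that $g=1$. The stabilizer in depth $r$ is then the diagonal copy of $G(E)_{a,r}\cap G(E)_{b,r}$. This group is the product of its intersections with $T(E)$ and the root subgroups, and the image of each factor is an $l$-subspace.
\end{proof}

\subsection{An example}\label{ss:example}

Let $G=\Gm$ and $\theta(g)=g^{-1}$. Then $X=\Gm$, with action $g\cdot x=g^2x$. If $p$ is odd, squaring is bijective on $K_n$, so
\[ K_n\bs X(F)=F^\times/K_n\cong\Z\times R^\times. \]
If $p=2$, take the $1$-close fields $\Q_2$ and $\Q_2(\sqrt2)$. The numbers of $G(F)$-orbits on $X(F)$ are $8$ and $16$. Bijections as in Theorem~\ref{thm:symmetric} preserve this number (see \S\ref{ss:proof-symmetric}), so they do not exist here.

\section{Moduli-space interpretations}\label{sect:moduli}

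Throughout this section $G$ is split over $\Z$. Fix a closed embedding $G\subset\GL(N)$ under which $T$ is diagonal.

\subsection{Equivariant bundles on $z_1z_2=t$}

Let $(A,\fm)$ be a complete noetherian local ring with finite residue field, and let $t\in\fm$. Put
\[ B=A[z_1,z_2]/(z_1z_2-t),\qquad S_A=\Spec B, \]
and let $\Gm$ act with weights $1$ and $-1$. Each graded piece $B_d$ is free of rank one over $A$.

A \emph{framed bundle} is a $\Gm$-equivariant principal $G$-bundle on $S_A$, together with invariant sections $\phi_i$ over the open sets $\{z_i\neq0\}$ for $i=1,2$. Let $\Bun_G(A)$ be the set of their isomorphism classes. The transition function $\phi_2^{-1}\phi_1$ is $\Gm$-invariant, so it defines a map
\[ \Psi:\Bun_G(A)\to G(A[t^{-1}]). \]
Exchanging $z_1$ with $z_2$ exchanges the two sections, and so replaces $\Psi$ by its inverse, as in~\cite[Theorem 1.1]{henderson}.

For $\lambda\in\Lambda$, let $\cF_\lambda$ be the trivial bundle with $\Gm$ acting through $\lambda$. Its framings are
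\begin{equation}\label{eqn:framing}
\phi_1=z_1^\lambda q_2,\qquad\phi_2=z_2^{-\lambda}q_1^{-1}\qquad(q_1,q_2\in G(A)),
\end{equation}
with transition function $q_1t^\lambda q_2$. Accordingly, put
\[ C_G(A)=\bigcup_{\lambda\in\Lambda}G(A)\,t^\lambda\,G(A). \]

Over a discrete valuation ring, the link between $S_A$ and the Cartan decomposition is due to Alper, Heinloth and Halpern-Leistner~\cite{ahh}. Graded rings of this kind over truncated bases also appear in the theory of displays~\cite{lau}. We give the arguments in the form we need.

\begin{lem}\label{lem:lift}
Let $Z\to S_A$ be smooth, affine and $\Gm$-equivariant, and let $J\subset(\fm,z_1,z_2)$ be a homogeneous ideal of $B$. Every invariant section of $Z$ over $B/J$ extends to an invariant section over $B$.
\end{lem}

\begin{proof}
Smoothness and the linear reductivity of $\Gm$ give compatible invariant sections over all $B/J^i$. We have
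\[ (J^i)_d\subset\fm^{\lceil(i-|d|)/2\rceil}B_d\qquad\text{for }i\geq|d|. \]
Since $B_d$ is complete and its submodules are closed, the graded homomorphisms $\cO(Z)\to B/J^i$ converge in each degree to the required homomorphism $\cO(Z)\to B$.
\end{proof}

\begin{prop}\label{prop:plane}
\begin{enumerate}
\item Every $\Gm$-equivariant $G$-bundle on $S_A$ is isomorphic to some $\cF_\lambda$.
\item If $t$ is not a zero divisor, then $\Psi$ is a bijection onto $C_G(A)$, and
\[ C_G(A)=G(A[t^{-1}])\cap C_{\GL(N)}(A). \]
\end{enumerate}
\end{prop}

\begin{proof}
The fibre of a bundle $\cF$ at the closed point $(\fm,z_1,z_2)$ is trivial by Lang's theorem. The action on it is given by a cocharacter, which is rationally conjugate to some $\lambda\in\Lambda$. Lemma~\ref{lem:lift}, applied to the scheme of isomorphisms $\cF_\lambda\to\cF$, proves (1).

By (1) and~\eqref{eqn:framing}, the image of $\Psi$ is $C_G(A)$. Let $S_A^\circ=\{z_1\neq0\}\cup\{z_2\neq0\}$. Comparing graded pieces shows that
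\[ \cO(S_A^\circ)=A[z_1^{\pm1}]\cap A[z_2^{\pm1}]=B. \]
Hence an invariant section over $S_A^\circ$ of an affine $S_A$-scheme extends uniquely to an invariant section over $S_A$. Applied to isomorphisms between bundles, this shows that $\Psi$ is injective.

Finally, suppose that $g\in G(A[t^{-1}])$ is the transition function of a framed $\GL(N)$-bundle $\mathcal E$. The two framings define an invariant section of $\mathcal E/G$ over $S_A^\circ$. The quotient $\GL(N)/G$ is affine because $G$ is reductive~\cite[Section 9]{alper}, so the section extends over $S_A$. It gives a framed $G$-bundle with transition function $g$. Thus $g\in C_G(A)$. The opposite inclusion is clear.
\end{proof}

\subsection{Truncation}

Let $E$ be a standard extension and let $s\in\frac1e\Z\cap(0,n]$. Put $R_{s,E}=\cO_E/\varpi^s=\cO_{E'}/\varpi'^s$. For this ring, and for $\cO_E$, $\cO_{E'}$ and $A_{s,E}$, we take $t=\tau$. The Cartan decomposition and Proposition~\ref{prop:plane} identify $\Bun_G(\cO_E)$ with $G(E)$.

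\begin{prop}\label{prop:truncation}
Reduction of bundles induces a bijection
\[ K_s(E)\bs G(E)/K_s(E)\simto\Bun_G(R_{s,E}), \]
and likewise for $E'$. Elements $g\in G(E)$ and $g'\in G(E')$ have the same image if and only if $(g,g')\in C_G(A_{s,E})$.
\end{prop}

\begin{proof}
Reduction is surjective by Proposition~\ref{prop:plane}(1), formula~\eqref{eqn:framing}, and the smoothness of $G$. If two framed bundles have isomorphic reductions, the isomorphism of the underlying bundles lifts by Lemma~\ref{lem:lift}. Their framings then differ by elements of $K_s(E)$. This proves the first assertion.

Write $g=q_1\tau^\lambda q_2$ with $q_i\in G(\cO_E)$, and choose $q'_i\in G(\cO_{E'})$ congruent to $q_i$. Then $g''=q'_1\tau'^\lambda q'_2$ has the same image as $g$. If $g'$ also has this image, then $g'\in K_s(E')g''K_s(E')$, so $(g,g')\in C_G(A_{s,E})$. The converse follows from~\eqref{eqn:framing}.
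\end{proof}

Together with Lemmas~\ref{lem:descent} and~\ref{lem:linear}, applied to the involution $g\mapsto\theta(g)^{-1}$, this gives diagram~\eqref{eqn:diagram}.

\subsection{Precision}

Let $\ul w=(w,w')$ be a pair of nonzero vectors of the same length over $L$ and $L'$. Define $m(\ul w)$ to be the largest $p$-integral $s\in(0,n]$ such that the coordinates of $\ul w$ generate an $A_s$-module of the form $\varpi^rA_s$. If there is no such $s$, put $m(\ul w)=0$. In other words, $m(\ul w)\geq s$ means that $w$ and $w'$ have the same least valuation $r$, and that $\varpi^{-r}w\equiv\varpi'^{-r}w'$ modulo $\varpi^s$.

For a tuple $\bd=(d_j)$ of $p$-integral numbers, let $\varpi^\bd$ multiply the $j$th coordinate by $\varpi^{d_j}$.

\begin{lem}\label{lem:vector}
We have $|m(\varpi^\bd\ul w)-m(\ul w)|\leq\max_j d_j-\min_j d_j$.
\end{lem}

\begin{proof}
We may assume that $\min d_j=0$. Put $\delta=\max d_j$ and $s=m(\ul w)$. By symmetry it suffices to show that $m(\varpi^\bd\ul w)\geq s-\delta$ when $s>\delta$. Rescale $\ul w$ so that its coordinates generate $A_s$. The two components of $\varpi^\bd\ul w$ are congruent modulo $\varpi^s$, and each has least valuation at most $\delta<s$. So they have the same least valuation $r\leq\delta$. After division by $\varpi^r$ they are congruent modulo $\varpi^{s-r}$.
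\end{proof}

Thus $\bd\mapsto m(\varpi^\bd\ul w)$ extends continuously to real $\bd$. We denote the extension by $m^\bd(\ul w)$.

Let $X$ be a separated $G$-scheme of finite type over $W(k)$. A \emph{precision function} on $X$ is a function $m:X(L)\times X(L')\to[0,n]$ such that the following hold.
\begin{enumerate}
\item[(P1)] The function $m$ is invariant under $\Delta$ and under $G(A_n)$.
\item[(P2)] For every standard $E$ and $s\in\frac1e\Z\cap(0,n]$, the relation $m\geq s$ pairs off the orbits of $K_s(E)$ on $X(E)$ and of $K_s(E')$ on $X(E')$.
\item[(P3)] These actions of $K_s(E)$ and $K_s(E')$ have linear stabilizers.
\item[(P4)] There is a constant $C$ such that $|m(\varpi^a\ul x)-m(\ul x)|\leq C\|a\|$ for all $\ul x$ and all $p$-integral $a\in V$.
\end{enumerate}
By (P4), the functions $m_a(\ul x)=m(\varpi^a\ul x)$ extend by continuity to all $a\in V$, and
\begin{equation}\label{eqn:lipschitz}
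|m_a(\ul x)-m_b(\ul x)|\leq C\|a-b\|.
\end{equation}
It is essential that $C$ does not depend on $\ul x$.

We now construct a precision function on the $(G\times G)$-scheme $G$. Let $w_i(g)$ be the vector of those $i\times i$ minors of $g$ that do not vanish identically on $G$, and put
\[ m(\ul g)=\min_{1\leq i\leq N}m(w_i(\ul g)). \]

To describe its symmetries, recall that the smooth group scheme $\Aut(G,T)$ is an extension of a discrete group by the adjoint torus $T_\ad$. Regard the cocharacter lattice $\Lambda_\ad$ of $T_\ad$ as lying in the span of the coroots in $V$. Each $c\in\Aut(G,T)(E)$ is uniquely $\Ad(\varpi^\mu)c_0$, with $\mu\in\frac1e\Lambda_\ad$ and $c_0\in\Aut(G,T)(\cO_E)$. It acts on $V$ by $a\mapsto c_0a-\mu$. We call $c$ and $c'\in\Aut(G,T)(E')$ \emph{congruent} if they have the same $\mu$ and $c_0\equiv c'_0$ modulo $\varpi^n$.

\begin{prop}\label{prop:precision}
The function $m$ is a precision function on $G$. For all $a,b\in V$ and all congruent pairs $\ul c=(c,c')$,
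\[ m_{a,b}(1,1)=n,\qquad m_{b,a}(\ul g^{-1})=m_{a,b}(\ul g),\qquad m_{ca,cb}(\ul c(\ul g))=m_{a,b}(\ul g). \]
\end{prop}

\begin{proof}
Let $A=A_{s,E}$ and $\ul g\in G(E\times E')$. We claim that
\begin{equation}\label{eqn:criterion}
m(\ul g)\geq s\iff\ul g\in C_G(A).
\end{equation}
The left side says that, for each $i$, the $i\times i$ minors generate an $A$-module $\tau^{r_i}A$. This clearly holds on $C_G(A)$.

Conversely, suppose that it holds. Since $A$ is local, some entry is $\tau^{r_1}$ times a unit. Row and column operations over $A$ bring the matrix to the form $\tau^{r_1}\operatorname{diag}(1,h)$, where $h$ has entries in $A$. The minors of size $i$ of $\operatorname{diag}(1,h)$ generate the same ideal as the minors of size $i-1$ of $h$. By induction on $N$ we get $\ul g\in C_{\GL(N)}(A)$. Proposition~\ref{prop:plane}(2) now gives $\ul g\in C_G(A)$, proving~\eqref{eqn:criterion}.

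Property (P1) is clear from the definition. Property (P2) follows from~\eqref{eqn:criterion} and Proposition~\ref{prop:truncation}, and (P3) is Lemma~\ref{lem:linear}. Under $g\mapsto\varpi^ag\varpi^{-b}$, the minor with row set $I$ and column set $J$ is multiplied by $\varpi^{d_{IJ}}$, where
\[ d_{IJ}(a,b)=\langle\chi_I,a\rangle-\langle\chi_J,b\rangle \]
and $\chi_I$ is the sum of the weights indexed by $I$. Lemma~\ref{lem:vector} gives (P4), and
\begin{equation}\label{eqn:real}
m_{a,b}(\ul g)=\min_i m^{\bd(a,b)}(w_i(\ul g))\qquad\text{for all }a,b\in V.
\end{equation}

The set $C_G(A)$ contains every $\tau^\lambda$, and is stable under inversion and under $\Aut(G,T)(A)$. Apply~\eqref{eqn:criterion} for all $E$ and $s$. This gives the first two identities, and the third when $\mu=0$, for $p$-integral $a,b$. They follow for all $a,b$ by continuity. Finally, $\chi_I-\chi_J$ lies in the root lattice whenever the minor is not identically zero, and $\Ad(\varpi^\mu)$ multiplies that minor by $\varpi^{d_{IJ}(\mu,\mu)}$. So the third identity for $\Ad(\varpi^\mu)$ follows from~\eqref{eqn:real}.
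\end{proof}

\subsection{Moving the base point}\label{ss:moving}

Fix a standard extension $E$. Given a precision function on $X$, and points $x\in X(E)$ and $x'\in X(E')$, write
\[ x\sim_ax'\iff m_a(x,x')\geq n. \]
For the $(G\times G)$-scheme $G$ we write $g\sim_{a,b}g'$.

\begin{prop}\label{prop:real}
Let $m$ be a precision function on $X$, and let $a\in V$.
\begin{enumerate}
\item For every real $s\in(0,n]$, the relation $m_a\geq s$ pairs off the orbits of $G(E)_{a,s}$ on $X(E)$ and of $G(E')_{a,s}$ on $X(E')$.
\item There is a neighbourhood of $a$ such that, for all $b$ in it and all $x,x'$, the relation $x\sim_bx'$ implies $x\sim_ax'$.
\end{enumerate}
\end{prop}

\begin{proof}
For $p$-integral $a$, the group $\Delta$ multiplies $\varpi^a$ by elements of $T(A_n)$. So $m_a$ is $\Delta$-invariant by (P1), and by continuity this holds for all $a$.

Suppose first that $a$ and $s$ are $p$-integral. Choose a standard $E_1\supset E$ whose ramification index clears their denominators. Over $E_1$, statement (1) is (P2) translated by $\varpi^a$. The resulting bijection of orbits is $\Gal(E_1/E)$-equivariant. By (P3) and Lemma~\ref{lem:descent}, taking fixed points gives (1) over $E$.

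For general $(a,s)$, enlarge $C$ so that $|\langle\alpha,b\rangle|\leq C\|b\|$ for all roots $\alpha$ and all $b\in V$. Choose $p$-integral $a_j\to a$ and $0<s_1<s_2<\cdots\to s$ such that
\[ C\|a_{j+1}-a_j\|\leq s_{j+1}-s_j. \]
Then $C\|a-a_j\|\leq s-s_j$. The numbers $s_j-\langle\alpha,a_j\rangle$ therefore approach $s-\langle\alpha,a\rangle$ from below. Hence $G(E)_{a_j,s_j}=G(E)_{a,s}$ for large $j$, and likewise over $E'$. By~\eqref{eqn:lipschitz}, the relations $m_{a_j}\geq s_j$ decrease with $j$, and their intersection is the relation $m_a\geq s$. For large $j$ they pair off the same orbits, so they coincide. This proves (1).

For (2), choose $0<\delta<n$ with $G(E)_{a,n-\delta}=G(E)_{a,n}$, and likewise over $E'$. By (1), the relations $m_a\geq n-\delta$ and $m_a\geq n$ coincide on $X(E)\times X(E')$. If $C\|a-b\|\leq\delta$, then $m_b\geq n$ implies the former, and hence the latter.
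\end{proof}

\begin{ex}
Take $G=\SL(2)$, $g=[\begin{smallmatrix}1&\varpi^n\\0&1\end{smallmatrix}]$ and $g'=1$. Let $\alpha$ be the positive root. If $\langle\alpha,b\rangle=-\delta$ with $0\leq\delta<n$, then $m_{b,b}(g,g')=n-\delta$. So the implication in Proposition~\ref{prop:real}(2) cannot be reversed.
\end{ex}

\begin{lem}\label{lem:translate}
Let $a,b\in V$. Suppose that $g\in G(E)$ and $g'\in G(E')$ satisfy $gb=a$ and $g\sim_{a,b}g'$. Then $g'b=a$, and:
\begin{enumerate}
\item for any precision function on a $G$-scheme, $x\sim_bx'$ implies $gx\sim_ag'x'$;
\item for any $c\in V$, $h\sim_{b,c}h'$ implies $gh\sim_{a,c}g'h'$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g=q\nu$, where $q\in G(E)_{a,0}$ and $\nu=\varpi^\mu\nu_0$, with $\nu_0\in N_G(T)(\cO_E)$ and $\nu b=a$. Write $q$ as a product of elements of $T(\cO_E)$ and elements $u_\alpha(\varpi^rz)$, where $z\in\cO_E$ and $r+\langle\alpha,a\rangle\geq0$. Lift $\nu_0$, the torus elements and the scalars $z$ to $A_{n,E}$. The product of the lifted factors is a pair $(g,g'')$ with $g''b=a$.

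For $p$-integral $d\in V$, property (P1) shows that:
\begin{itemize}
\item the lift of $\nu$ carries $m_d$ to $m_{\nu d}$;
\item the lifted torus elements preserve $m_d$;
\item the lift of $u_\alpha(\varpi^rz)$ preserves $m_d$ whenever $r+\langle\alpha,d\rangle\geq0$.
\end{itemize}
By continuity these statements hold for real $d$. Hence $m_a(gx,g''x')=m_b(x,x')$. The same reasoning, applied to the first factor of $G\times G$, gives $m_{a,c}(gh,g''h')=m_{b,c}(h,h')$.

Taking $h=h'=1$ and $c=b$ shows that $g\sim_{a,b}g''$. By Proposition~\ref{prop:real}(1),
\[ g'\in G(E')_{a,n}\,g''\,G(E')_{b,n}=G(E')_{a,n}\,g''. \]
The group $G(E')_{a,n}$ fixes $a$ and preserves the relations $\sim_a$ and $\sim_{a,c}$. So we may replace $g''$ by $g'$.
\end{proof}

\section{Hecke modules}\label{sect:hecke}

\subsection{Transfer of the group and the involution}\label{ss:transfer}

Let $\bG$ be a tamely ramified connected reductive $F$-group, possibly equipped with an involution $\theta$. When $\theta$ is present, we assume that $p$ is odd.

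\begin{lem}\label{lem:torus}
There is a $\theta$-stable maximal $F$-torus $\bT\subset\bG$ that splits over $L$ and contains a maximal $F$-split torus $\bS$.
\end{lem}

\begin{proof}
There is a $\theta$-stable maximal $F$-split torus $\bS$, by~\cite[Section 2]{hw}. Let $\bM$ be its centralizer. Let $\mathcal T$ be the set of $F$-tori in $\bM$ that become maximal split tori over the maximal unramified extension $F^{\mathrm{ur}}$. They all contain $\bS$. By~\cite[Section 5.1]{bt}, the set $\mathcal T$ is nonempty, and each member extends to a torus in the unique parahoric group scheme of $\bM$, with special fibre a maximal torus.

The special fibre of this group scheme is solvable, since $\bM$ is anisotropic modulo its centre and $k$ is finite. Its maximal tori are therefore conjugate under the $k$-points of its unipotent radical. Transporters between tori are smooth, so the conjugating elements lift. Thus the pro-$p$ radical $Q$ of the parahoric subgroup acts transitively on $\mathcal T$. For each $\theta$-stable open normal subgroup $Q_1\subset Q$, the set $Q_1\bs\mathcal T$ has odd cardinality, and so has a $\theta$-fixed point. Passing to the limit gives a $\theta$-stable member of $\mathcal T$.

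Let $\bT$ be its centralizer in $\bG$. As $\bG$ is quasi-split over $F^{\mathrm{ur}}$, this is a maximal torus lying in a Borel subgroup over $F^{\mathrm{ur}}$. It splits over $L$ because $\bG$ does.
\end{proof}

Choose a standard $E$ that splits $\bT$, and identify $(\bG,\bT)_E$ with a split pair $(G,T)_E$. Let $\Gamma=\Gal(E/F)$. Let $\Sigma=\Gamma\times\Z/2$ if $\theta$ is present, with $\Z/2$ acting trivially on $E$; otherwise let $\Sigma=\Gamma$. The $F$-structure and the involution are given by a cocycle
\[ c:\Sigma\to\Aut(G,T)(E). \]

Congruence defines a $\Gamma$-equivariant isomorphism
\[ \Aut(G,T)(E)/T_\ad(E)_n\cong\Aut(G,T)(E')/T_\ad(E')_n, \]
where the subscript denotes the kernel of reduction modulo $\varpi^n$ on integral points. With the action of $\Sigma$ twisted by $c$, the abelian profinite group $T_\ad(E')_n$ is filtered by semilinear representations. So its $H^1$ and $H^2$ vanish. There is therefore a cocycle $c'$ congruent to $c$, unique up to conjugation by $T_\ad(E')_n$.

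The cocycle $c'$ defines $\bG'$, $\bT'$ and $\theta'$ over $F'$. This is the tame form of a standard construction; compare~\cite{chaiyu,gan2}. If $\bG$ is split we take $E=F$.

From now on $\Gamma$ acts on $G(E)$ and $G(E')$ by the twisted actions, with fixed points $\bG(F)$ and $\bG'(F')$. The two cocycles give the same affine action of $\Sigma$ on $V$. Put $\cA=V^\Gamma$. By tame descent~\cite{kp}, $\cA$ is the apartment of $\bS$, and for $a\in\cA$ we have
\[ U_a=G(E)_{a,n}^\Gamma,\qquad U'_a=G(E')_{a,n}^\Gamma. \]
We check in \S\ref{ss:proof-group} that $\cA$ is also a full apartment for $\bG'(F')$. This is not used before then.

\begin{prop}\label{prop:cosets}
For $a,b\in\cA$, the relation $\sim_{a,b}$ pairs off the double cosets $U_a\bs\bG(F)/U_b$ and $U'_a\bs\bG'(F')/U'_b$.
\end{prop}

\begin{proof}
It pairs off the double cosets over $E$ and $E'$ by Proposition~\ref{prop:real}. It is invariant under the twisted action of $\Gamma$ by Proposition~\ref{prop:precision}. Apply Lemmas~\ref{lem:descent} and~\ref{lem:linear}.
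\end{proof}

We also need the following identity, which is basic in the work of Schneider--Stuhler~\cite{ss} and Meyer--Solleveld~\cite{ms}:
\begin{equation}\label{eqn:convex}
\eps_a\eps_d\eps_b=\eps_a\eps_b\qquad\text{if $d$ lies on the segment $[a,b]\subset\cA$.}
\end{equation}
To see it, factor $G(E)_{d,n}$ according to the sign of $\langle\alpha,b-a\rangle$. The negative and zero parts lie in $G(E)_{a,n}$, and the positive part lies in $G(E)_{b,n}$. The factorization is unique and $\Gamma$-equivariant. So $U_d\subset U_aU_b$, which gives~\eqref{eqn:convex}. The same argument applies over $F'$.

\subsection{Matchings}

Let $Y$ be a $\bG(F)$-set and $Y'$ a $\bG'(F')$-set. A \emph{matching} between them is a family of relations $\sim_a$, for $a\in\cA$, such that:
\begin{enumerate}
\item[(M1)] $\sim_a$ pairs off the orbits of $U_a$ and $U'_a$;
\item[(M2)] each $a$ has a neighbourhood such that $\sim_b$ implies $\sim_a$ for all $b$ in it;
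\item[(M3)] if $g\in\bG(F)$ and $g'\in\bG'(F')$ satisfy $gb=a$ and $g\sim_{a,b}g'$, then $y\sim_by'$ implies $gy\sim_ag'y'$.
\end{enumerate}
By (M1) we get an isomorphism $\beta_a$ from the $U_a$-invariant functions on $Y$ to the $U'_a$-invariant functions on $Y'$. The functions may take values in any $\Z[1/p]$-algebra. The map $\beta_a$ preserves the property of being supported on finitely many orbits.

\begin{prop}\label{prop:hecke}
Suppose that a matching is given. If $g\in\bG(F)$ and $g'\in\bG'(F')$ satisfy $g\sim_{a,b}g'$, then
\[ \beta_a(\eps_agf)=\eps'_ag'\beta_b(f) \]
for every $U_b$-invariant function $f$ on $Y$.
\end{prop}

\begin{proof}
\emph{Step 1: $gb=a$.} Here $g'b=a$ by Lemma~\ref{lem:translate}, so the idempotents may be omitted. The assertion is then (M3).

\emph{Step 2: $g=g'=1$.} Say that $b$ is \emph{near} $a$ if it lies in a neighbourhood of $a$ on which (M2) holds and~\eqref{eqn:nested} holds with $r=n$ for both $E$ and $E'$. In that case $U_b$ is normal in $U_a$, and the bijections of (M1) identify the projection
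\[ U_b\bs Y\to U_a\bs Y \]
with its primed version. On $U_a$-invariant functions, $\eps_b$ is pullback along this projection. On $U_b$-invariant functions, $\eps_a$ is the unweighted mean over its fibres, because $U_a/U_b$ acts transitively on each fibre. So the assertion holds for both ordered pairs $(a,b)$ and $(b,a)$.

For general $a$ and $b$, compactness gives points $a=a_0,a_1,\dots,a_r=b$, in order along the segment, such that in each consecutive pair one point is near the other. By~\eqref{eqn:convex},
\[ \eps_a\eps_b=\eps_{a_0}\eps_{a_1}\cdots\eps_{a_r}, \]
and likewise over $F'$. The assertion follows by composition.

\emph{Step 3: the general case.} The points $a$ and $gb$ lie in a common apartment for $\bG(F)$, and the stabilizer of $a$ acts transitively on the apartments containing $a$. Hence $g=qh$ with $q,h\in\bG(F)$, where $qa=a$ and $d=hb$ lies in $\cA$. By Proposition~\ref{prop:cosets}, choose $q',h'\in\bG'(F')$ with $q\sim_{a,a}q'$ and $h\sim_{d,b}h'$. Then $q'a=a$ and $h'b=d$. Since $\eps_agf=q\,\eps_a(hf)$, Steps 1 and 2 give
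\[ \beta_a(\eps_agf)=\eps'_aq'h'\beta_b(f). \]

It remains to show that
\begin{equation}\label{eqn:decomp}
g'\in U'_a\,q'h'\,U'_b.
\end{equation}
Proposition~\ref{prop:precision} gives $1\sim_{d,a}1$ and $h^{-1}\sim_{b,d}h'^{-1}$. By Lemma~\ref{lem:translate}(2), $h^{-1}\sim_{b,a}h'^{-1}$, that is, $h\sim_{a,b}h'$. A second application gives $g\sim_{a,b}q'h'$. Now~\eqref{eqn:decomp} follows from Proposition~\ref{prop:cosets}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:group}}\label{ss:proof-group}

The bijections are those of Proposition~\ref{prop:cosets}. Write $\xi\mapsto\xi'$ for their linear extensions.

Fix $d\in\cA$. The relations $\sim_{a,d}$ form a matching between $\bG(F)/U_d$ and $\bG'(F')/U'_d$, by Proposition~\ref{prop:cosets}, Proposition~\ref{prop:real}(2) and Lemma~\ref{lem:translate}(2). Let $f_0$ and $f'_0$ be the characteristic functions of the base points, so that $\beta_d(f_0)=f'_0$. For $\xi\in\cH_{a,b}$ and $\eta\in\cH_{b,d}$, Proposition~\ref{prop:hecke} gives
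\[ (\xi\eta)'f'_0=\beta_a(\xi\eta f_0)=\xi'\eta'f'_0. \]
An element of $\cH'_{a,d}$ is determined by its effect on $f'_0$. Hence $(\xi\eta)'=\xi'\eta'$.

Next we show that the maximal split subtorus $\bS'$ of $\bT'$ is maximal split in $\bG'$, so that $\cA$ is an apartment for $\bG'(F')$. Let $\bM$ and $\bM'$ be the centralizers of $\bS$ and $\bS'$. Restricting the cocycles shows that $\bM'$ is a transfer of $\bM$, so everything above applies to this pair. The apartment of $\bM(F)$ maps to a single point of the reduced building. By Proposition~\ref{prop:cosets} and~\eqref{eqn:decomp}, every element of $\bM'(F')$ fixes the corresponding point of the reduced building of $\bM'(E')$. So $\bM'$ has no noncentral split torus, and $\bS'$ is maximal.

Finally, depth is constant on Bernstein components~\cite{mp}. So the representations of depth less than $n$, meaning those whose irreducible subquotients all have this property, form a direct factor of the category of smooth representations. An irreducible representation has depth less than $n$ exactly when it has a nonzero $U_a$-fixed vector for some $a\in\cA$. The representations $C_c^\infty(\bG(F)/U_a)$ are therefore finitely generated projective generators of this factor. It follows that $\pi\mapsto(\pi^{U_a})_{a\in\cA}$ is an equivalence onto the modules over the linear category with morphism spaces $\cH_{a,b}\otimes\C$. The same holds over $F'$, and we have just identified the two linear categories.\qed

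\subsection{Proof of Theorem~\ref{thm:symmetric}}\label{ss:proof-symmetric}

For $x\in X(F)$ and $x'\in X'(F')$, define
\[ x\sim_ax'\iff x\sim_{a,\theta a}x'. \]
We check that this is a matching.

Let the generator $\sigma$ of $\Z/2\subset\Sigma$ act on $G(E)$ and on $U=G(E)_{a,n}\times G(E)_{\theta a,n}$ by
\[ \sigma(x)=\theta(x)^{-1},\qquad\sigma(u,v)=(\theta(v),\theta(u)). \]
These actions are compatible and commute with $\Gamma$. We have $G(E)^\Sigma=X(F)$ and $U^\Sigma=\{(u,\theta(u))\mid u\in U_a\}$. By Proposition~\ref{prop:precision},
\[ m_{a,\theta a}(\sigma(\ul x))=m_{\theta a,a}(\theta(\ul x))=m_{a,\theta a}(\ul x). \]
So the bijection of double cosets over $E$ and $E'$ is $\Sigma$-equivariant. Since $p$ is odd, Lemmas~\ref{lem:descent} and~\ref{lem:linear} apply to $\Sigma$ and give (M1).

Property (M2) is Proposition~\ref{prop:real}(2) at the point $(a,\theta a)$.

For (M3), suppose that $gb=a$, $g\sim_{a,b}g'$ and $x\sim_{b,\theta b}x'$. Lemma~\ref{lem:translate}(2) gives $gx\sim_{a,\theta b}g'x'$. Also $\theta(g)$ carries $\theta b$ to $\theta a$, and $\theta(g)\sim_{\theta a,\theta b}\theta'(g')$. Invert, apply Lemma~\ref{lem:translate}(2) with $\theta(g)$, and invert again. The result is
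\[ gx\theta(g)^{-1}\sim_{a,\theta a}g'x'\theta'(g')^{-1}, \]
as required.

The $U_a$-orbits on $X(F)$ are compact and open, so Proposition~\ref{prop:hecke} gives the isomorphisms of Hecke modules.

Two points $x,y$ lie in the same $\bG(F)$-orbit if and only if $\eps_ag1_{U_ax}$ is nonzero at $y$ for some $g$. So the bijections match $\bG(F)$-orbits with $\bG'(F')$-orbits. Since $1\sim_a1$, they match $\bG(F)/\bH(F)$ with $\bG'(F')/\bH'(F')$.

The $U_a$-fixed vectors of the smoothly induced representation $I=\operatorname{Ind}_{\bH(F)}^{\bG(F)}\C$ are all the functions on $U_a\bs\bG(F)/\bH(F)$. By Proposition~\ref{prop:hecke}, the equivalence of Theorem~\ref{thm:group} matches the summands of depth less than $n$ in $I$ and $I'$. The last assertion of the theorem follows from Shapiro's lemma, $\Ext^i_{\bH(F)}(\pi,\C)\cong\Ext^i_{\bG(F)}(\pi,I)$.\qed

\section{The spherical case}\label{sect:spherical}

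\subsection{A precision function}

Let $G$ be split, and let $X\subset\overline X$ be a log homogeneous compactification. Using the boundary of a compactification to describe the orbits of a compact open subgroup is an idea familiar from~\cite{bk,sv}.

Let $P\to\overline X$ be the $\Gm^r$-torsor of trivializations of the line bundles $\cO(D_j)$. Their canonical sections define a $G$-invariant morphism
\[ f:P\to\mathbb A^r. \]
Locally, $f_j$ is an equation of $D_j$ multiplied by the $j$th fibre coordinate. So $f$ is smooth, and its relative tangent bundle is the pullback of $T_{\overline X}(-\log D)$. That bundle is generated by the Lie algebra of $G$.

A point $x\in X(L)$ extends to $\overline X(\cO_L)$. It has a unique lift $\tilde x\in P(\cO_L)$ such that $f(\tilde x)$ is a tuple of the form $\varpi^{\bd(x)}$. If $\bd(x)=\bd(x')$, let $m(x,x')$ be the largest $p$-integral $s\in[0,n]$ with $\tilde x\equiv\tilde x'$ modulo $\varpi^s$. Otherwise put $m(x,x')=0$.

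\begin{prop}\label{prop:log}
This $m$ is a precision function on $X$.
\end{prop}

\begin{proof}
The lift $x\mapsto\tilde x$ commutes with $G(\cO_L)$. It commutes with $\Delta$ up to a tuple of roots of unity in $\Gm^r$, which is determined by $\bd(x)$ and the Galois element and is the same on both sides. This gives (P1).

For a standard $E$, let $Y_\bd$ be the fibre of $f$ over $\varpi^\bd\in\mathbb A^r(\cO_E)$. Then $X(E)=\bigsqcup_\bd Y_\bd(\cO_E)$. Each $Y_\bd$ is smooth over $\cO_E$, and the orbit maps $G\to Y_\bd$ are smooth. By Hensel's lemma,
\[ K_s(E)\bs X(E)=\bigsqcup_\bd Y_\bd(R_{s,E}). \]
The right side is the same for $E'$, which gives (P2). The stabilizer of $\tilde x$ is a smooth subgroup scheme, so its image in each graded piece of $K_s(E)$ is the Lie algebra of its special fibre. This gives (P3).

For (P4), choose a $G$-linearized very ample line bundle $\cL_0$ such that each $\cL_j=\cL_0(D_j)$ is also very ample. Put $V_j=H^0(\overline X,\cL_j)^*$, and choose a basis of weight vectors in each $V_j$. Let $\hat P$ be the torsor of trivializations of $\cL_0,\dots,\cL_r$. It is a $\Gm$-torsor over $P$, and a $G$-stable closed subscheme of $\prod_j(V_j\smallsetminus0)$. Rescaling the factors multiplies each $f_j$ by a ratio of the scalars.

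Thus $m(\ul x)\geq s>0$ exactly when $\ul x$ lifts to a point $(\ul w_j)\in\hat P(A_s)$ at which $f$ is a tuple of powers of $\varpi$. Suppose that this holds. Let $a$ be $p$-integral, and let $\delta$ be the largest difference between the values at $a$ of two weights of the same $V_j$. If $\delta<s$, Lemma~\ref{lem:vector} gives
\[ \varpi^a\ul w_j=\varpi^{r_j}\ul w_j^*, \]
where the coordinates of $\ul w_j^*$ generate $A_{s-\delta}$. The point $(\ul w_j^*)$ lies in $\hat P$ over $L\times L'$. It therefore lies in $\hat P(A_{s-\delta})$, because $\hat P$ is closed. It lifts $\varpi^a\ul x$, and its image under $f$ is again a tuple of powers of $\varpi$. Hence $m(\varpi^a\ul x)\geq m(\ul x)-\delta$. Replacing $a$ by $-a$ gives the opposite estimate, and (P4) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spherical}}

Take $E=F$ and $\cA=V$. By Proposition~\ref{prop:log}, Proposition~\ref{prop:real} and Lemma~\ref{lem:translate}(1), the relations $\sim_a$ form a matching between $X(F)$ and $X(F')$. The $U_a$-orbits are compact and open, since the orbit maps are smooth. Proposition~\ref{prop:hecke} gives the first two assertions.

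Now let $X_0$ be a homogeneous spherical $G$-variety over a number field. Over a finite Galois extension it has a projective toroidal compactification. The closure of $X_0$ in the product of the Galois conjugates of this compactification descends to the number field. An equivariant resolution of singularities then gives a smooth projective compactification with simple normal crossing boundary. It is toroidal, because it dominates a toroidal compactification.

In characteristic zero, the logarithmic tangent bundle of a smooth complete toroidal variety is generated by the Lie algebra of $G$~\cite{bb}. Also, some ample line bundle is $G$-linearized. These data and properties spread out over the ring of integers with finitely many primes inverted. At each remaining unramified place the completed local ring is a Witt ring, and over it we obtain a log homogeneous compactification.\qed

\end{document}
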